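# Formally gradient equations can be chaotic

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a bounded domain, $u_t=\Delta u+f(u)$ is a gradient flow and has no chaotic dynamics. On $\mathbb R^N$, its temporal entropy is known to vanish when $N\le2$, and its entropy per unit volume vanishes for all $N$. We show that the temporal entropy of the unbalanced Nagumo equation is infinite for every $N\ge4$. In fact, every free Borel flow embeds in its attractor, so that every aperiodic ergodic flow is realized by an invariant measure. The same holds for $N=3$ in an arbitrarily weakly heterogeneous medium. The solutions are concatenations of infinitely many rings, each of which arrives from infinity and then decays through a secondary instability.

## 1 Introduction

A system that dissipates energy and receives none usually comes to rest. In an unbounded medium the total energy is infinite, and this reasoning is no longer conclusive. Much of it nevertheless survives for reaction-diffusion equations with a local energy balance. Their solutions need not converge [10], but the known results on invariant measures and entropy [5, 6, 13, 15] suggest that they cannot be chaotic in time. To our knowledge, this question has remained open in every dimension $N\ge3$.

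Propositions 1.2 and 1.5 show that chaos does occur. Beyond low dimensions, the energy balance does not exclude any aperiodic ergodic flow.

**Entropy in a scalar equation.** Consider
$$u_t=\Delta u+f(u),\qquad x\in\mathbb R^N,\tag{1.1}$$
with $f$ smooth. Let $\mathcal A$ be the set of solutions defined for all $t\in\mathbb R$ with values in a fixed compact interval $I$. It is compact under locally uniform convergence, and translations in time and space act on it. For the Nagumo nonlinearity
$$f(u)=u(1-u)(u-a),\qquad 0<a<\tfrac12,\tag{1.2}$$
and $I\supset[0,1]$, it consists of the trajectories in the global attractor.

Let $n_\varepsilon(R,\tau)$ be the largest number of elements of $\mathcal A$ that pairwise differ by more than $\varepsilon$ somewhere in $[-R,R]^N\times[0,\tau]$. Following [3], set
$$h_\varepsilon(R)=\limsup_{\tau\to\infty}\tau^{-1}\log n_\varepsilon(R,\tau).$$
The *temporal entropy*, that is, the topological entropy of time translation on $\mathcal A$, is $\sup_{\varepsilon,R}h_\varepsilon(R)$.

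**Why one expects no chaos.** Multiply (1.1) by $\psi^2u_t$, where $\psi(x)$ has compact support, and integrate. Since $\nabla u$ is bounded on $\mathcal A$, Young's inequality gives
$$\int_0^\tau\!\!\int\psi^2u_t^2\le C\int\psi^2+C\tau\int|\nabla\psi|^2.\tag{1.3}$$
Estimates of this type underlie the closest earlier results.

**Theorem 1.1** (Gallay–Slijepčević [5, 6], Zelik [15]). *If $N\le2$, every time-invariant probability measure on $\mathcal A$ is concentrated on steady states, so the temporal entropy is zero. For all $N$ and $\varepsilon>0$, $h_\varepsilon(R)=o(R^N)$.*

The first statement follows from (1.3), because $\int|\nabla\psi|^2$ can be made arbitrarily small with $\psi=1$ on a given ball. The argument also applies, in any dimension, to measures that are in addition invariant under an $(N-2)$-dimensional space of spatial translations.

**Earlier non-gradient examples.** For $N\ge3$, time-periodic solutions exist for suitable $x$-dependent nonlinearities [5]. Temporal chaos can be produced by a constant drift, which carries spatially disordered steady states past the observer [16]. It also occurs in non-variational Ginzburg-Landau equations [14]. None of these examples has the form (1.1).

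**Counterexample: all aperiodic flows.** Our hypothesis depends on a dimension $D\ge2$.

**(H$_D$)** We have $f(0)=0>f'(0)$. The equation $\Delta Q+f(Q)=0$ has a positive, radial, strictly decreasing solution on $\mathbb R^D$ that vanishes at infinity. The kernel of $L=\Delta+f'(Q)$ in $L^2$ is spanned by $\partial_1Q,\dots,\partial_DQ$.

Lewin and Rota Nodari [9] prove (H$_D$) for all $D\ge2$ for double-power nonlinearities, including $-u^3+u^2-\kappa u$ with $0<\kappa<2/9$. This is (1.2) after scaling. From now on, $I=[-2,Q(0)+2]$.

**Proposition 1.2** (Universality). *Let $N\ge4$ and assume* (H$_{N-1}$). *For each $0\le n\le N-4$, the action of $\mathbb R\times\mathbb R^n$ on $\mathcal A$ by translations in time and in the last $n$ coordinates is universal, in the sense of the following definition.*

**Definition 1.3** (Universal actions). An action of $\mathbb R^{1+n}$ on $\mathcal A$ is *universal* if

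- every free Borel action of $\mathbb R^{1+n}$ on a standard Borel space admits an injective, equivariant Borel map into $\mathcal A$;
- every continuous action of $\mathbb R^{1+n}$ on a compact metric space is a continuous factor of a compact invariant subset of $\mathcal A$.

Here, free means that all stabilizers are trivial. For $n=0$, this excludes only fixed points and periodic orbits. Every ergodic flow on a standard probability space that is not carried by a single orbit is therefore isomorphic to the flow of (1.1) with some invariant measure, without any change of time. This includes the Bernoulli flows of every entropy. In particular, *the temporal entropy of the Nagumo equation is infinite for $N\ge4$*.

We also quantify the second part of Theorem 1.1.

**Proposition 1.4** (Growth of entropy). *For all $N$, $f$ and $\varepsilon>0$, we have $h_\varepsilon(R)\le C_\varepsilon R^{N-1}\log R$ for $R\ge2$. Under the assumptions of Proposition 1.2, $h_\varepsilon(R)\ge cR^{N-4}$ for some $c>0$, all $\varepsilon\le Q(0)/2$ and all large $R$.*

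**Multiplicity by concatenation.** Our construction resembles one of Avery, Holzer and Scheel [2]. They follow a primary front by a secondary front, across an intermediate state that may be unstable. The choices available at the junctions produce more invasion fronts than the leading edge predicts. We concatenate in time, and arrange for the secondary connection to return to the state from which the primary one started. The concatenation can then be repeated indefinitely, and the choices encode an orbit of any free flow.

**Example 1: Shrinking rings.** For Proposition 1.2, the primary connection is a ring with cross-section $Q$ that shrinks by curvature. It converges to $0$ locally as $t\to-\infty$. The intermediate state $Q$ is unstable, and the secondary connection is its decay to $0$.

Two such rings in a common plane would overlap in the distant past. We therefore place the rings in different complex lines of $\mathbb C^2$. A free action allows us to choose these lines equivariantly, with enough separation for gluing.

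Several ingredients have precedents. Ancient shrinking spheres were constructed in [4], and the Hopf action was used for concentration on circles in [11]. Symbolic dynamics by multibump gluing is a standard method; see [12, 17]. Our choice of lines adapts the multiscale colorings of [1].

**Example 2: Drifting spots.** For bounded $B$, the equation
$$u_t=e^{-B(x)}\operatorname{div}\big(e^{B(x)}\nabla u\big)+f(u)\tag{1.4}$$
is again formally gradient. If the derivatives of $B$ are also bounded, it satisfies (1.3), and has zero temporal entropy for $N\le2$. In this class we find the exact threshold.

**Proposition 1.5** (Three dimensions). *Assume* (H$_3$). *There is a smooth radial $B$ on $\mathbb R^3$, arbitrarily small in $C^1$ and vanishing at infinity with all derivatives, for which time translation on the set $\mathcal A$ of* (1.4) *is universal.*

We do not settle the homogeneous equation (1.1) for $N=3$.

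## 2 Proof of Proposition 1.2, first part — a single ring

We rescale so that $f'(0)=-1$, and cut off $f$ outside $I$ so that all its derivatives are bounded. Write $x=(x',x'',\zeta)\in\mathbb C\times\mathbb C\times\mathbb R^{N-4}$. In Sections 2 and 3, all functions of $x$ are invariant under the Hopf action $(x',x'')\mapsto e^{i\theta}(x',x'')$.

Given a radius $\rho(t)$, set $\langle t\rangle=1+|t|$ and
$$\Gamma(t)=\{|x'|=\rho(t),\ x''=0,\ \zeta=0\},\qquad d=\operatorname{dist}(x,\Gamma(t)),\qquad w=e^{-(d+t_+)/4}.$$
Since $d$ is $1$-Lipschitz in $x$, the heat kernel gives
$$e^{s\Delta}e^{-d/4}\le Ce^{s/4}e^{-d/4},\qquad s\ge0.\tag{2.1}$$

We call a linear operator between weighted sup-norm spaces of continuous functions *tame* if it is bounded and preserves locally uniform convergence of bounded sequences. Products and norm limits of tame operators are tame.

**Lemma 2.1.** *There are $p\ge3$, a continuous nonincreasing $\rho>0$ that is constant for $t\ge0$, and an entire solution $W$ of* (1.1) *with values in $[-1,Q(0)+1]$, such that the following hold with $\beta=1/2$.*

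(a) *As $t\to-\infty$, $\rho\asymp|t|^\beta$, $-\rho'\asymp|t|^{\beta-1}$ and $\sup_x|W-Q(d)|=O(1/|t|)$.*

(b) *$|W|\le Cw$, and $W(\cdot,0)\ge\frac34Q(0)$ on $\Gamma(0)$.*

(c) *The operator $\partial_t-\Delta-f'(W)$ has a tame right inverse $G$ with*
$$\sup\frac{|Gh|}{w\langle t\rangle^{1-p}}\le C\sup\frac{|h|}{w\langle t\rangle^{-p}}.$$

We first work on $t\le t_0$. We choose an integer $p$, then a small $\delta>0$, then a very negative $t_0$. Until these are fixed, constants $C$ are independent of all three, provided $t_0$ is sufficiently negative in terms of $p$ and $\delta$.

**The primary connection.** Near $\Gamma(t)$, use the coordinates
$$y=\big(|x'|-\rho,\ x''\overline{x'}/|x'|,\ \zeta\big)\in\mathbb R^{N-1},\qquad |y|=d.$$
For $u(x,t)=v(y,t)$, equation (1.1) becomes
$$v_t=\Delta_yv+f(v)+\mathcal Rv,\qquad
\mathcal R=\Big(\rho'+\frac1{\rho+y_1}\Big)\partial_1+\frac{(y_2\partial_3-y_3\partial_2)^2}{(\rho+y_1)^2}.$$
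We substitute
$$v=Q+\sum_{j=2}^{2p}\rho^{-j}Q_j(y),\qquad \rho'=-\rho^{-1}+\sum_{j=2}^{2p}c_j\rho^{-j},\tag{2.2}$$
with $Q_j$ radial in $(y_2,\dots,y_{N-1})$. The terms of order $\rho^{-1}$ cancel. At order $\rho^{-j}$ we obtain
$$LQ_j+c_j\partial_1Q=h_j,$$
where $h_j$ is determined by lower orders. By symmetry, $h_j\perp\partial_iQ$ for $i\ge2$. By (H$_{N-1}$), there is a unique $c_j$ and a unique solution $Q_j\perp\ker L$. Since $f'(Q)\to-1$, comparison and elliptic estimates show inductively that all derivatives of $Q_j$ are $O(e^{-\vartheta|y|})$ for every $\vartheta<1$.

Fix a solution of the equation for $\rho$ with $\rho\to\infty$ as $t\to-\infty$. Then $\rho\rho'\to-1$ and $\rho^2\sim2|t|$. Let $\chi$ be a smooth cutoff in $|y|/\rho$, equal to $1$ for $|y|\le\rho/4$ and to $0$ for $|y|\ge\rho/2$. The residual of $U=\chi v$ is $O_p(\rho^{-2p-1})e^{-d/4}$. Hence, for $t\le t_0$,
$$|U_t-\Delta U-f(U)|\le|t|^{-p}e^{-d/4},\qquad |U-Q(d)|\le C|t|^{-1}e^{-d/4}.\tag{2.3}$$
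On the support of $\chi$, the coefficients of $\mathcal R$ are bounded by $C(1+|y|^2)/|t|$. These constants do not depend on $p$, because $c_2$ and $Q_2$ do not.

**Inverting the linearization.** Let $Y$ be the space of continuous $\phi$ on $\mathbb R^{N-1}$ with $e^{|y|/2}\phi\to0$ at infinity, with the weighted sup norm. On $Y$, the operator $L$ is a relatively compact perturbation of $\Delta-1$. Its spectrum in $\operatorname{Re}\lambda\ge-1/2$ consists of finitely many eigenvalues of finite multiplicity. They are real and semisimple since $Y\subset L^2$.

Let $\Pi_s,\Pi_c,\Pi_u$ be the stable, center and unstable projections. Since $\partial_1Q$ changes sign, the principal eigenvalue $\lambda_*$ is positive. Its eigenfunction $\phi_*>0$ decays faster than $Q$. Fix $\mu>0$ below all positive eigenvalues, and set
$$m(t)=|t|^{-p}+\delta^2e^{\mu(t-t_0)},\qquad \hat m(t)=m(t)+\int_{-\infty}^tm,\qquad \|h\|_m=\sup_{x,\ t\le t_0}\frac{|h|}{me^{-d/4}}.$$
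Define $\|\cdot\|_{\hat m}$ likewise. We may assume $0\le m'\le\mu m$, $|\rho'|\le1$ and $|t_0|\ge\delta^{-2}$.

We claim that $\mathcal L=\partial_t-\Delta-f'(U)$ has a tame right inverse from $\|\cdot\|_m$ to $\|\cdot\|_{\hat m}$, of norm at most $C$. Let $\|h\|_m\le1$ and define
$$\psi(t)=\int_0^\infty e^{s(\Delta-1)}h(t-s)\,ds.$$
By (2.1), $\|\psi\|_m\le C$. Parabolic regularity gives the same weighted bound for local Hölder norms. Regard $S=(f'(Q)+1)\chi\psi$ as a function of $(y,t)$, and solve $\phi_t=L\phi+S$ by
$$\phi(t)=\int_{-\infty}^te^{(t-s)L}(\Pi_s+\Pi_c)S(s)\,ds-\int_t^{t_0}e^{(t-s)L}\Pi_uS(s)\,ds.$$
The semigroup bounds and Schauder estimates give
$$|\phi|+|\nabla\phi|+|\nabla^2\phi|\le C\hat me^{-|y|/2}.$$
Now
$$\mathcal L(\psi+\chi\phi)-h=\big[\chi^2(f'(Q)+1)-f'(U)-1\big]\psi+\chi\big(f'(Q)-f'(U)\big)\phi-\chi\mathcal R\phi+E,$$
where $E$ contains derivatives of $\chi$ and is supported in $|y|\ge\rho/4$. By (2.3) and the bound on $\mathcal R$, the right side is at most
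$$C\frac{\hat m}{|t|}e^{-d/4}\le C\Big(\frac1{p-1}+\frac1{|t_0|}\Big)me^{-d/4}.$$
We fix $p$ so large that, for very negative $t_0$, this is at most $\frac12me^{-d/4}$. A Neumann series then gives the right inverse. Each operator used is tame, by dominated convergence and the Schauder bounds. This proves the claim.

We also note that $\hat m\le C(|t|^{1-p}+\delta^2e^{\mu(t-t_0)})$. Since $p\ge3$ and $|t|\ge\delta^{-2}$, this implies
$$\big(\delta e^{\mu(t-t_0)}+\hat m\big)\hat m\le C\delta m.\tag{2.4}$$

**The secondary connection.** We excite the instability of $Q$ in the downward direction, setting
$$V=U-\delta e^{\lambda_*(t-t_0)}\chi\phi_*.$$
The residual $r=\Delta V+f(V)-V_t$ satisfies
$$|r|\le C\big(|t|^{-p}+\delta|t|^{-1}e^{\lambda_*(t-t_0)}+\delta^2e^{2\lambda_*(t-t_0)}\big)e^{-d/4},$$
so $\|r\|_m\le C$. The function $W=V+z$ solves (1.1) if
$$\mathcal Lz=r+f(V+z)-f(V)-f'(U)z.$$
On a ball of fixed radius in $\|\cdot\|_{\hat m}$, the right side has Lipschitz constant $O(\delta)$ by (2.4). For small $\delta$, the contraction principle gives a solution with $\|z\|_{\hat m}\le C$. In particular,
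$$|W(\cdot,t_0)-\chi(Q-\delta\phi_*)|\le C_0\delta^2e^{-d/4}.\tag{2.5}$$
By (2.4) and another Neumann series, the claim also holds with $f'(W)$ in place of $f'(U)$.

We next show that the forward continuation of $W$ decays. On $\mathbb R^{N-1}$, let $\bar v_0=Q-\delta\phi_*+C_0\delta^2$. For small $\delta$, we have $\delta\phi_*\le Q$ and
$$\Delta\bar v_0+f(\bar v_0)=-\delta\lambda_*\phi_*+C_0\delta^2f'(Q)+O(\delta^2\phi_*^2+\delta^4)<0.$$
Indeed, $f'(Q)\le-1/2$ outside a ball, and $\phi_*$ is bounded below inside it. The solution $\bar v$ of $v_t=\Delta v+f(v)$ starting at $\bar v_0$ thus decreases to a radial steady state $v_\infty\ge0$. This state is small near infinity, and hence decays exponentially.

Suppose $v_\infty\ne0$. Then $\partial_1v_\infty$ is a sign-changing zero mode, so $\Delta+f'(v_\infty)$ has a positive principal Dirichlet eigenvalue on a large ball. The integral of $\bar v-v_\infty>0$ against its eigenfunction eventually increases, a contradiction. Thus $v_\infty=0$. Together with $\bar v\le\bar v_0$, this gives a time $\tau$ with $\sup\bar v(\cdot,\tau)\le2C_0\delta^2$.

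Fix $\delta$ so small that, in addition, $f(u)/u\le-3/4$ for $0<|u|\le3C_0\delta^2$. We now let $t_0\to-\infty$. On $[t_0,t_0+\tau]$, (2.1) gives $|W|\le C_\tau e^{-d(\cdot,t_0)/4}$, uniformly in $t_0$. In the coordinates $y$ frozen at time $t_0$, every local limit of $W(\cdot,t_0+\cdot)$ solves $v_t=\Delta v+f(v)$. By (2.5), it lies between $-C_0\delta^2$ and $\bar v$. For sufficiently negative $t_0$, therefore, $W$ stays in $[-1,Q(0)+1]$ and
$$\sup|W(\cdot,t_0+\tau)|\le3C_0\delta^2.$$

Fix such a $t_0$, translate it to $0$, and set $\rho(t)=\rho(0)$ for $t\ge0$. Constants may now depend on all these choices. Comparison and (2.1) give $|W|\le Ce^{-t/2-d/4}$ for $t\ge0$. With (2.3) and (2.5), this proves (a) and (b).

On $t\le0$, the weights $m$ and $\hat m$ are comparable to $\langle t\rangle^{-p}$ and $\langle t\rangle^{1-p}$, which gives (c) there. For $t\ge0$, continue $Gh$ by solving the initial value problem. Since $\sup_x|f'(W)+1|$ is integrable on $t\ge0$, the evolution operator is dominated by $Ce^{(t-s)(\Delta-1)}$. The bound (2.1) then gives (c) for all $t$. ∎

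## 3 Proof of Proposition 1.2, second part — concatenating rings

For $g=(t,\zeta)\in\mathbb R\times\mathbb R^{N-4}$, let $|g|$ be the maximum norm, and set
$$[g]=\max\big(|t|,\ |\zeta|_\infty^{5N}\big).$$
An *event* is a pair $(g,P)$ with $P\in\mathbb C$, $|P|\le1$. Given $c_0>0$ and $T>2$, a nonempty set $\mathcal C=\{(g_k,P_k)\}$ of events is *admissible* if
$$|g_j-g_k|\ge T,\qquad |P_j-P_k|\ge c_0[g_j-g_k]^{-4/5}\qquad(j\ne k).\tag{3.1}$$
We give admissible sets the topology of local convergence of discrete sets.

The unitary matrix
$$O_P=\frac1{\sqrt{1+|P|^2}}\begin{pmatrix}1&-\bar P\\P&1\end{pmatrix}$$
commutes with the Hopf action. With $g_k=(t_k,\zeta_k)$, put
$$W_k(x,t)=W\big(O_{P_k}^{-1}(x',x''),\ \zeta-\zeta_k,\ t-t_k\big).$$
Define $\Gamma_k,d_k,w_k,G_k$ by the same change of variables.

**Lemma 3.1.** *Given $c_0$, for all large $T$ there is a continuous, injective map $\mathcal C\mapsto u[\mathcal C]\in\mathcal A$ on admissible sets that commutes with translations in $(t,\zeta)$. It satisfies*
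$$\Big|u[\mathcal C]-\sum_kW_k\Big|\le C\eta\sum_kw_k\langle t-t_k\rangle^{1-p},\tag{3.2}$$
*where $C$ is independent of $T$, and $\eta\to0$ as $T\to\infty$.*

**Separation.** Let $j\ne k$ with $t_j\le t_k$, and put
$$s=\max\big(t-t_j,\ t_k-t,\ |\zeta_j-\zeta_k|_\infty\big).$$
Then $s$ is at least $|t-t_j|$, $|t-t_k|$ and $|g_j-g_k|/2$. One of four cases occurs.

1. If $s=t-t_j$, then $w_j\le e^{-s/4}$.
2. If $|\zeta_j-\zeta_k|_\infty^{5N}\ge s^{11/20}$, the circles $\Gamma_j(t)$ and $\Gamma_k(t)$ are at distance at least $s^{11/(100N)}$.
3. If $s=t_k-t$ and $t_k-t_j\ge s^{11/20}$, their radii differ by at least $cs^{\beta-9/20}$, by Lemma 2.1(a).
4. Otherwise $s=t_k-t$ and $[g_j-g_k]\le s^{11/20}$. The distance from $\Gamma_k(t)$ to the plane of $\Gamma_j(t)$ is then at least $\frac12\rho(-s)|P_j-P_k|\ge cs^{\beta-11/25}$.

Since $\beta>9/20$, we have $w_jw_k\le\exp(-cs^\gamma)$ in all cases, for some $\gamma>0$. The $g_j$ are $T$-separated, so summation gives
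$$\sum_{j\ne k}(w_jw_k)^{1/8}\le\eta\langle t-t_k\rangle^{-p}\qquad\text{for every }k,\tag{3.3}$$
with $\eta\to0$ as $T\to\infty$. We assume $\eta\le1$.

At a given point $(x,t)$, let $w_i$ be the largest weight, and let $\sigma=\sum_{j\ne i}w_j^{1/4}$. By (3.3), $\sigma\le\eta\langle t-t_i\rangle^{-p}$. Moreover,
$$\sum_{j\ne i}w_j\le w_i^{3/4}\sigma,\qquad \sum_{j,l:\,j\ne l}w_jw_l\le3w_i^{3/2}\sigma.\tag{3.4}$$
The partition of unity $\theta_k=w_k^2/\sum_jw_j^2$ satisfies $\theta_k\le(w_k/w_i)^{3/2}$. Hence
$$\theta_k\sum_{j,l:\,j\ne l}w_jw_l\le3w_k^{3/2}\sigma\le3\eta\,w_k\langle t-t_k\rangle^{-p}.\tag{3.5}$$
For $k=i$, the last step uses the bound on $\sigma$. For $k\ne i$, it uses $w_k^{1/2}\le(w_iw_k)^{1/4}$ and (3.3).

**Gluing.** We seek $u=\sum_ku_k$ with $u_k=W_k+z_k$. Set
$$J=f\Big(\sum_ju_j\Big)-\sum_jf(u_j),\qquad \|z\|=\sup_k\sup_{x,t}\frac{|z_k|}{w_k\langle t-t_k\rangle^{1-p}},$$
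and consider the system
$$z_k=G_k\big[f(W_k+z_k)-f(W_k)-f'(W_k)z_k+\theta_kJ\big].\tag{3.6}$$
The interaction $J$ vanishes when all $u_j=0$, and
$$|\partial J/\partial u_j|=|f'(u)-f'(u_j)|\le C\sum_{l\ne j}|u_l|.$$
On $\|z\|\le1$, both $J$ and its Lipschitz constant in $z$ are therefore bounded by $C\sum_{j\ne l}w_jw_l$.

By (3.5) and Lemma 2.1(c), the right side of (3.6) has norm at most $C(\|z\|^2+\eta)$. On a ball of radius $r\le1$, its Lipschitz constant is at most $C(r+\eta)$. For large $T$, there is a unique small fixed point, with $\|z\|\le C\eta$.

Summing the equations $\partial_tu_k=\Delta u_k+f(u_k)+\theta_kJ$ shows that $u$ is a bounded distributional solution of (1.1), and hence a classical one. It satisfies (3.2). By (3.4), $|u-W_i|\le C\eta$, so its values lie in $I$. Uniqueness of the fixed point gives equivariance.

**Continuity.** On compact sets of $(x,t)$, we have $w_k\le C\exp(-c|g_k|^\beta)$. All sums above thus have uniformly small tails there.

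Let admissible sets converge to an admissible $\mathcal C$, and follow the events that converge to a given event of $\mathcal C$. Since $G$ is tame, induction shows that the corresponding component of each Picard iterate of (3.6) converges locally uniformly. The iterates approach the fixed point at a uniform rate, so the solutions converge locally uniformly to $u[\mathcal C]$.

**Injectivity.** Suppose $u[\mathcal C]=u[\mathcal C']=u$. Fix an event $k$ of $\mathcal C$ and a continuous path $x(t)\in\Gamma_k(t)$. By (3.2), (3.3) and Lemma 2.1(a),
$$u=Q(d_k)+O(1/|t|)\quad\text{within bounded distance of }x(t),\qquad t\to-\infty.\tag{3.7}$$
By (3.2) and (3.4), some weight $w_j'$ of $\mathcal C'$ is then at least $c_1$ at $(x(t),t)$, where $c_1>0$ is independent of $T$. For large $T$, (3.3) allows at most one weight to exceed $c_1/2$. The index $j$ is therefore constant for very negative $t$, and (3.7) also holds with $d_j'$.

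Since $d_j'(x(t),t)$ is bounded while $\rho\to\infty$, we have $P_j'=P_k$. The difference of the radii, $e(t)=\rho(t-t_k)-\rho(t-t_j')$, tends to zero. Evaluating (3.7) at $x(t)$ gives $Q(|\zeta_j'-\zeta_k|)=Q(0)$, so $\zeta_j'=\zeta_k$.

Finally, choose $r_0>0$ with $Q'(r_0)\ne0$, and evaluate at distance $r_0$ radially outward from $x(t)$. This gives $e(t)=O(1/|t|)$. If $t_j'\ne t_k$, then $|e(t)|\asymp|t|^{\beta-1}$, a contradiction. Thus $\mathcal C\subset\mathcal C'$, and equality follows by symmetry. ∎

## 4 Proof of Proposition 1.2, third part — encoding an action

We use two results from descriptive set theory.

- A free Borel action of $\mathbb R^{1+n}$ has a Borel set that meets every orbit and whose points on each orbit are separated by a uniform positive distance [7].
- A Borel graph with all degrees less than an integer $D$ has a proper Borel coloring with $D$ colors, and a maximal independent set that is Borel [8].

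Let $\mathbb R^{1+n}$ act freely on a standard Borel space $X$. Set
$$\Lambda=2^{5N},\qquad b=\Lambda^{4/5},\qquad c_0=\frac1{2b},$$
and take $T$ from Lemma 3.1. The two results give a Borel set $\Sigma\subset X$ that meets every orbit, such that $\xi,g\xi\in\Sigma$ implies $g=0$ or $|g|\ge T$.

**Choosing the planes.** We construct an injective Borel map $P$ from $\Sigma$ to the unit disc with
$$|P(g\xi)-P(\xi)|\ge c_0[g]^{-4/5}\qquad(\xi,g\xi\in\Sigma,\ g\ne0).\tag{4.1}$$

Let $K_s=\{g:[g]\le\Lambda^s\}$ and $D=2\cdot4^n\Lambda$. We define colorings $\kappa_s:\Sigma\to\{1,\dots,D\}$ so that $(\kappa_1,\dots,\kappa_s)$ distinguishes $\xi$ from $g\xi$ whenever $g\in K_s\setminus\{0\}$. For $s=0$ there are no such pairs.

Given the first $s-1$ colorings, join $\xi$ to $g\xi$ if $g\in K_s\setminus\{0\}$ and all previous colors agree. The box $K_s$ is a union of $D$ boxes, within each of which all differences belong to $K_{s-1}$. By induction, each of these contains at most one point among $\xi$ and its neighbors. The graph thus has degrees less than $D$, and we let $\kappa_s$ be a proper coloring.

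Choose Borel functions $e_s:\Sigma\to\{0,1\}$ that together separate points. Since $2D\le(b/2)^2$, the pairs $(\kappa_s,e_s)$ can be represented by distinct Gaussian integers $a_s$ with real and imaginary parts in $\{0,\dots,b/2-1\}$. Define
$$P(\xi)=\sum_{s\ge1}a_s(\xi)b^{-s}.$$
Then $|P|<1$. If two digit sequences differ at or before place $s$, their sums differ by at least $b^{-s}/2$. This proves injectivity. Choosing $s$ with $\Lambda^{s-1}<[g]\le\Lambda^s$ proves (4.1).

**The embedding.** For $\xi\in X$, the set
$$\mathcal C(\xi)=\{(g,P(g\xi)):g\xi\in\Sigma\}$$
is admissible, where we regard $\mathbb R^n$ as a coordinate subspace of $\mathbb R^{N-4}$. It is a Borel function of $\xi$, since Borel sets with countable sections have Borel projections. It determines $\xi$, since $P$ is injective.

Replacing $\xi$ by $h\xi$ moves all events by $-h$, which translates the argument of the solution by $h$. By Lemma 3.1, $\xi\mapsto u[\mathcal C(\xi)]$ is the required embedding.

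**Continuous factors.** Let $\mathbb R^{1+n}$ act continuously on a compact metric space $X_0$. Choose a continuous surjection $\pi$ from the Cantor set onto $X_0$, and let $Z=T\mathbb Z^{1+n}$. Consider the families $(c_g)_{g\in Z}$ in the Cantor set with $\pi(c_{g+h})=h\pi(c_g)$ for all $g,h\in Z$. Let $\Sigma$ be the product of this space with $1+n$ dyadic odometers.

The space $\Sigma$ is compact and zero-dimensional, and $Z$ acts freely on it. Its suspension $X=(\Sigma\times\mathbb R^{1+n})/Z$ factors continuously onto $X_0$.

For this section $\Sigma$, the colorings can be chosen continuous. At each step, partition $\Sigma$ into finitely many clopen independent sets, and treat these in turn, giving each point the least available color. The $e_s$ can also be chosen continuous. The embedding of $X$ is then continuous, and hence a homeomorphism onto a compact invariant subset of $\mathcal A$. ∎

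## 5 Proof of Proposition 1.4 — growth of entropy

**Upper bound.** For $\tau\ge R^2$, (1.3) and the Cauchy–Schwarz inequality give
$$\int_0^\tau\!\!\int_{[-2R,2R]^N}|u_t|\le C(\tau R^N)^{1/2}(R^N+\tau R^{N-2})^{1/2}\le C\tau R^{N-1}.\tag{5.1}$$
Both $u_t$ and $\nabla u$ are bounded on $\mathcal A$. Choose a space-time grid, depending on $\varepsilon$, on whose cells every $u\in\mathcal A$ oscillates by at most $\varepsilon/16$.

For each spatial cell meeting $[-R,R]^N$, record the average of $u$ at time $0$, rounded to a multiple of $\varepsilon/16$. At later grid times, update the record in the same way, but only if it is off by more than $\varepsilon/4$. Two solutions with the same records differ by less than $\varepsilon$ throughout the window.

Between updates, an average changes by at least $\varepsilon/8$. By (5.1), there are at most $C_\varepsilon\tau R^{N-1}$ updates among $C_\varepsilon\tau R^N$ possible positions. Each has boundedly many possible values. Counting gives
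$$\log n_\varepsilon(R,\tau)\le C_\varepsilon R^N+C_\varepsilon\tau R^{N-1}\log R.$$

**Lower bound.** Apply Section 4 with $n=N-4$ to the action of $\mathbb R^{N-3}$ on itself, with $\Sigma=T\mathbb Z^{N-3}$. This gives an admissible set with one event at each lattice point. All its nonempty subsets are admissible.

Choose $x_k\in\Gamma_k(t_k)$. By (3.2), (3.3) and Lemma 2.1(b), the solution belonging to a subset satisfies $u(x_k,t_k)\ge\frac34Q(0)-C\eta$ if event $k$ is present, and $|u(x_k,t_k)|\le C\eta$ if it is absent. For large $T$, these values differ by more than $Q(0)/2$. For large $R$ and $\tau$, the window contains at least $c\tau R^{N-4}$ of the points $(x_k,t_k)$, and their events can be chosen independently. ∎

## 6 Proof of Proposition 1.5 — spots in three dimensions

Normalize $f'(0)=-1$. Let $B=\epsilon B_0$, where $B_0$ is smooth and radial with $B_0=-8|x|^{-1/8}$ for $|x|\ge1$. Take any $\epsilon>0$ small enough that $|\nabla B|\le1/4$.

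**A single spot.** We repeat Section 2 without the Hopf symmetry, with $\Gamma(t)=\{\rho(t)e_1\}$ and $y=x-\rho e_1$. The semigroup of $\Delta+\nabla B\cdot\nabla$ replaces the heat semigroup. It still satisfies (2.1), since the drift displaces a diffusion path by at most $s/4$ in time $s$. The remainder is now
$$\mathcal R=\big(\rho'e_1+\nabla B(\rho e_1+y)\big)\cdot\nabla.$$
The difference $\nabla B(\rho e_1+y)-\epsilon\rho^{-9/8}e_1$ has an expansion in $\rho^{-17/8},\rho^{-25/8},\dots$ with coefficients polynomial in $y$. We therefore replace (2.2) by
$$v=Q+\sum_{j=17}^{17p}\rho^{-j/8}Q_j,\qquad \rho'=-\epsilon\rho^{-9/8}+\sum_{j=17}^{17p}c_j\rho^{-j/8}.$$
At each order we again solve $LQ_j+c_j\partial_1Q=h_j$, with $h_j$ radial in $(y_2,y_3)$.

Since $\rho^{17/8}\sim\frac{17}8\epsilon|t|$, the estimates (2.3) hold, and the coefficients of $\mathcal R$ are $O((1+|y|)/|t|)$. The constants are again independent of $p$. The rest of Section 2 used only these bounds, (2.1), and local convergence to the equation without drift. Lemma 2.1 thus holds with $\beta=8/17$.

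**Concatenation.** Identify $\mathbb R^3=\mathbb R\times\mathbb C$, and let $O_P$ be the shortest rotation taking $e_1$ to $(1,P)/\sqrt{1+|P|^2}$. Equation (1.4) is invariant under these rotations. The distance from $\rho\,O_Pe_1$ to the line through $O_{P'}e_1$ is at least $\frac12\rho|P-P'|$. Since $8/17>9/20$, Sections 3 and 4 apply as written, with $n=0$ and no variable $\zeta$. ∎

## 7 Discussion

We have shown that a local energy balance does not prevent temporal chaos, even for a homogeneous scalar equation with a cubic nonlinearity. Every ring loses energy throughout its life. Recurrence is possible because further rings keep arriving from infinity, and their planes and arrival times carry the information.

The construction also gives simple recurrent motions. The von Koch snowflake has a continuous parametrization by $\mathbb R/\mathbb Z$ with
$$|P(s)-P(s')|\ge c\operatorname{dist}(s,s')^{\log3/\log4}.$$
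This exponent is less than $4/5$. For badly approximable $\alpha$, the sets $\{((kT,0),P(s+k\alpha))\}_{k\in\mathbb Z}$ are therefore admissible for a suitable $c_0$. Lemma 3.1 yields an invariant topological two-torus with quasi-periodic flow.

Several questions are not answered here. For (1.1) with $N=3$, any two planes through the origin share a line, and our separation argument fails. The balanced Allen–Cahn equation has no ground state and is not covered. We also do not know the true growth exponent of $h_\varepsilon(R)$, which lies between $N-4$ and $N-1$.

Finally, our rings have unstable cross-sections, so the chaos found here need not be visible for typical initial data. It would be interesting to know whether gradient systems with stable filaments admit a robust version.

## References

[1] P. Assouad, Plongements lipschitziens dans $\mathbb R^n$, *Bull. Soc. Math. France* 111 (1983).

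[2] M. Avery, M. Holzer and A. Scheel, Pulled fronts are not (just) pulled, arXiv:2508.14864.

[3] P. Collet and J.-P. Eckmann, The definition and measurement of the topological entropy per unit volume in parabolic PDEs, *Nonlinearity* 12 (1999).

[4] M. del Pino and K. Gkikas, Ancient shrinking spherical interfaces in the Allen–Cahn flow, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 35 (2018).

[5] Th. Gallay and S. Slijepčević, Energy flow in formally gradient partial differential equations on unbounded domains, *J. Dynam. Differential Equations* 13 (2001).

[6] Th. Gallay and S. Slijepčević, Distribution of energy and convergence to equilibria in extended dissipative systems, *J. Dynam. Differential Equations* 27 (2015).

[7] A. S. Kechris, Countable sections for locally compact group actions, *Ergodic Theory Dynam. Systems* 12 (1992).

[8] A. S. Kechris, S. Solecki and S. Todorcevic, Borel chromatic numbers, *Adv. Math.* 141 (1999).

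[9] M. Lewin and S. Rota Nodari, The double-power nonlinear Schrödinger equation and its generalizations: uniqueness, non-degeneracy and applications, *Calc. Var. Partial Differential Equations* 59 (2020).

[10] P. Poláčik and E. Yanagida, Localized solutions of a semilinear parabolic equation with a recurrent nonstationary asymptotics, *SIAM J. Math. Anal.* 46 (2014).

[11] B. Ruf and P. N. Srikanth, Singularly perturbed elliptic equations with solutions concentrating on a 1-dimensional orbit, *J. Eur. Math. Soc.* 12 (2010).

[12] É. Séré, Looking for the Bernoulli shift, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 10 (1993).

[13] S. Slijepčević, Entropy of scalar reaction-diffusion equations, *Math. Bohem.* 139 (2014).

[14] D. Turaev and S. Zelik, Analytical proof of space-time chaos in Ginzburg-Landau equations, *Discrete Contin. Dyn. Syst.* 28 (2010).

[15] S. Zelik, Formally gradient reaction-diffusion systems in $\mathbb R^n$ have zero spatio-temporal topological entropy, *Discrete Contin. Dyn. Syst.*, supplement volume (2003).

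[16] S. Zelik, Spatial and dynamical chaos generated by reaction-diffusion systems in unbounded domains, *J. Dynam. Differential Equations* 19 (2007).

[17] S. Zelik and A. Mielke, Multi-pulse evolution and space-time chaos in dissipative systems, *Mem. Amer. Math. Soc.* 198 (2009).
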